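# Loop-erased random walk converges to a function of Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that in two and three dimensions the scaling limit of loop-erased random walk is a deterministic function of the limiting Brownian path. The function is the same for all Markov chains that converge to Brownian motion and whose independent copies intersect.

## 1. Introduction

Loop-erased random walk (LERW) is the simple path left over when the loops of a random walk are deleted in the order in which they close; see §1.4. It also describes the branches of the uniform spanning tree [P91, W96].

In dimension four and above its scaling limit is Brownian motion [L91]. In dimension two the limit is SLE$_2$ [S00, LSW04], and this remains true on planar graphs whose walk converges to Brownian motion [YY11]. In dimension three, Kozma [K07] proved that LERW on $2^{-n}\mathbb Z^3$ in a polyhedron converges in law as a compact set, with a limit invariant under dilations and rotations. The limit is a simple curve [SS18], and convergence holds in the natural parametrization [LS18]. Recently Cai, Li and Shiraishi [CLS26], following [C26], characterized its law through the Brownian loop soup. This gives convergence in Lipschitz domains and invariance in law under inversion. They also announce work with Croydon on universality of the spanning tree.

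These are statements about laws. On a graph the loop-erasure is a function of the walk, and Schramm asked whether this survives in the limit (see [K07, §1]). Brownian motion has no first loop, and whether two nearby strands of a walk meet is decided at the lattice scale. The limit might therefore keep randomness that Brownian motion has lost. In the plane, Zhan [Z12] constructed a coupling in which SLE$_2$ is a loop-erasure of Brownian motion, and Berestycki and Sauzedde [BS26] proved that the walk and its loop-erasure converge jointly in law. The pathwise problem is listed as open in both dimensions in [CLS26]. We answer Schramm's question positively.

For each $n$, let $X_n$ be a Markov chain on a countable set $V_n$ whose states have positions in $\mathbb R^d$. We assume that bounded sets contain finitely many states, and that every point is a limit of states $v_n\in V_n$. The sequence is **admissible** if the following hold.

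**(A)** If $v_n\to x$ and $D\ni x$ is a ball, then $X_n$ started at $v_n$ and stopped on leaving $D$ converges in law, as a curve, to Brownian motion started at $x$ and stopped likewise.

**(B)** There is $c_0>0$ such that, whenever $v_n$ and $v_n'$ converge to points of a ball $B(y,r)$, independent copies of $X_n$ started at $v_n,v_n'$ and stopped on leaving $B(y,4r)$ have a common state with probability at least $c_0-o(1)$.

**Theorem 1.** *Let $d=2$ or $3$. There is a Borel map $\mathcal L$ from curves to curves with the following property. Let $(X_n)$ be admissible, and let $D$ be a polyhedron or a bounded Lipschitz domain. Start $X_n$ at $a_n\to a\in D$, start a Brownian motion $W$ at $a$, and stop both on leaving $D$. Then*
$$(X_n,\operatorname{LE}(X_n))\longrightarrow (W,\mathcal L(W))\quad\text{in law}.$$
*Equivalently, in every coupling in which $X_n\to W$ in probability, $\operatorname{LE}(X_n)\to\mathcal L(W)$ in probability.*

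Thus Kozma's limit and SLE$_2$ are both functions of Brownian motion. Besides $\mathbb Z^d$, the theorem covers all the isotropic graphs of [K07], and the supercritical percolation cluster, for which convergence was conjectured there. The map $\mathcal L$ commutes almost surely with each similarity and, for $d=3$, with inversion. See §5.

Theorem 1 follows from a statement in which the domain plays no role.

**Theorem 2.** *Let $(X_n)$ be admissible and coupled so that $X_n\to W$. Let $T_n,T$ be finite random times with $X_n[0,T_n]\to W[0,T]$ in probability. If $W(T)\notin W[0,T)$ almost surely, then $\operatorname{LE}(X_n[0,T_n])\to\mathcal L(W[0,T])$ in probability.*

In particular, Wilson's algorithm can be run in the continuum. Given independent Brownian motions $W^1,\dots,W^k$ started in a ball $D$, stop $W^j$ on hitting $\partial D\cup\gamma^1\cup\dots\cup\gamma^{j-1}$ and put $\gamma^j=\mathcal L(W^j)$.

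**Theorem 3.** *Assume (A). Then (B) holds if and only if, for all balls $D$, all $k$ and all starting states converging in $D$, the stopped walks and branches of Wilson's algorithm for $X_n$ converge in law to those of the continuum algorithm.*

We do not prove that $\mathcal L(W)$ is the only loop-erasure of $W$ in the deterministic sense of [Z12]. Our results leave open the existence of exceptional ones, which no admissible approximation produces.

### 1.1. Sketch of the proof

Cut the walk into short blocks using a Poisson clock. We replace every block by an independent block with the same ends, possibly taken from another admissible chain, and show that the loop-erasure hardly moves. It is then nearly a function of finitely many points of the path, and this function does not depend on the chain.

Two devices come from [K07]. The replacements are made in random order, and in a few spatial rounds that stop small changes from accumulating. There the pieces are cubes of the lattice and laws are compared. Here the pieces are time intervals and paths are compared.

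Apart from quasi-loops, a replacement matters only if the two loop-erasures stay apart although they are continued by the same walk. Lemma 1.1 gives the joint law of the two continuations exactly. It shows that one of them can be closed into a loop, weighted by the random walk loop measure. This loop must escape from the loop-erasure without touching it, and must return without touching the part preceding the block. Summed over the location of the block, the first requirement gives a capacity, which is essentially bounded. The second gains a power of the block size, by a Beurling-type estimate. So with high probability no replacement matters.

### 1.2. About the settings

We assume no reversibility, planarity, ellipticity or rate of convergence. Some condition like (B) is needed. Simple random walk on $\mathbb Z^d\times(\mathbb Z/n^2\mathbb Z)^3$, projected to $n^{-1}\mathbb Z^d$, satisfies (A). However, it behaves as a walk in dimension at least five and has no macroscopic loops to erase.

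### 1.3. Preliminaries

Throughout, $d\in\{2,3\}$. Curves are taken modulo reparametrization, and $\operatorname{dist}$ is the infimum of the uniform distance over parametrizations. This metric is complete and separable. A sequence of states is identified with the polygonal curve through their positions. For unstopped paths, $X_n\to W$ means convergence in probability after stopping on leaving any ball about the starting point. Such couplings exist by (A) and Skorokhod's theorem.

We write $\eta\cup Y$ for concatenation. For a simple path $\eta$, $\eta[u,x]$ is the part between the states $u$ and $x$, and $\eta[0,x)$ is the part before $x$. The **$s$-grid** of a path consists of time $0$ and the successive times at which the path has moved by $s$ since the previous grid time. Constants $c,C$ may change from line to line. Standard Brownian hitting estimates are used freely.

### 1.4. Loop erasure

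Let $Y$ be a finite path, followed by a step to a cemetery $\partial$. The **last exit** from a state $v$ is the step made at the last visit to $v$. Following last exits from $v$ gives a simple path $\beta(v)$, the **branch** of $v$. Times of last visits increase along a branch. By definition, $\operatorname{LE}(Y)=\beta(Y_0)$. We use three elementary facts.

* **(L1)** If two paths have the same start and the same last exits outside a set $B$, their loop-erasures agree up to and including the first entrance to $B$.
* **(L2)** If $\eta=\operatorname{LE}(X)$, then $\operatorname{LE}(X\cup Y)$ follows $\eta$ to the first state $x$ of $\eta$ visited by $Y$, and then follows the branch of $x$ in $Y$.
* **(L3)** If $\omega=\operatorname{LE}(Y)$, then $Y$ consists of **attached loops** $Y[a_i,b_i]$ at $\omega_i$, with $a_{i+1}=b_i+1$. After $b_i$ it avoids $\omega[0,i]$. For $t\ge a_i$, the path $\operatorname{LE}(Y[0,t])$ begins with $\omega[0,i]=\operatorname{LE}(Y[0,a_i])$.

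**Theorem (Lyons, Peres and Schramm [LPS03, Lemma 4.1 and Remark 1.3]).** *Let $X,Y$ be independent copies of a Markov chain, started at arbitrary states and stopped on leaving a set which they leave almost surely. For every fixed path $\eta$ ending at $X_0$,*
$$\mathbb P(\operatorname{LE}(\eta\cup X)\cap Y\ne\emptyset)\ge2^{-8}\,\mathbb P(X\cap Y\ne\emptyset).\tag{1}$$

Now fix a chain with transition probabilities $P$ which is almost surely killed. Let $G_\Omega$ be its Green function in $\Omega$. Then $h_\Omega(y,x)=G_\Omega(y,x)/G_\Omega(x,x)$ is the probability of reaching $x$ from $y$ within $\Omega$. If $F\subset\Omega$ is a finite set of states, each equipped with one step $v\to F(v)$, put
$$\nu_\Omega(F)=\det\big(G_\Omega(v,v')\big)_{v,v'\in F}\prod_{v\in F}P(v,F(v)).$$
The Schur complement formula gives
$$\nu_\Omega(F)=\nu_\Omega(F_1)\,\nu_{\Omega\setminus F_1}(F\setminus F_1),\qquad F_1\subset F.\tag{2}$$
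For a simple path $\zeta$ whose final step leaves $\Omega$, $\nu_\Omega(\zeta)$ is the probability that the chain, started at the first state of $\zeta$ and stopped on leaving $\Omega$, has loop-erasure $\zeta$ [LL10, Chapter 9].

Let $\Phi_\Omega(y,F)$ be the probability that the chain started at $y$ stays in $\Omega$ until killed and that all steps of $F$ are last exits. For a simple path $\zeta$ from $x$ to $\partial$,
$$\Phi_\Omega(y,\zeta)=h_\Omega(y,x)\nu_\Omega(\zeta).\tag{3}$$
A **fork** with leaves $x,x'$ and junction $z$ consists of such a $\zeta$ and a simple path from $x'\notin\zeta$, stopped when it first meets $\zeta$ at a state $z\ne x$. For related formulas about the entire tree of a covering walk, see [HLT19, FM21].

**Lemma 1.1.** *For a fork $F\subset\Omega$,*
$$\Phi_\Omega(y,F)=\nu_\Omega(F)\big[h_\Omega(y,x)h_{\Omega\setminus x}(z,x')+h_\Omega(y,x')h_{\Omega\setminus x'}(z,x)\big].\tag{4}$$

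*Proof.* When $y=x$ the bracket equals $h_\Omega(z,x')$: decompose according to whether $x$ is hit before $x'$.

We use induction on the size of $F$. The state of $F$ with the earliest last visit is a leaf. The case that it is $x$ contributes
$$G_\Omega(y,x)\,P(x,x_1)\,\Phi_{\Omega\setminus x}(x_1,F\setminus x),\qquad x_1=F(x).$$
The last factor equals $\nu_{\Omega\setminus x}(F\setminus x)h_{\Omega\setminus x}(z,x')$. If $x_1=z$, this is (3). Otherwise it is the induction hypothesis, with the chain started at a leaf. By (2) we obtain the first term of (4). The leaf $x'$ gives the second. ∎

Let $\mu$ assign to each unrooted oriented loop which is not a repetition of a shorter one the product of its transition probabilities.

Let $\eta,\eta'$ be simple paths ending at $y$, let $Y$ be the chain started at $y$, and put $\gamma=\operatorname{LE}(\eta\cup Y)$, $\gamma'=\operatorname{LE}(\eta'\cup Y)$. Let $x,x'$ be the first states of $\eta,\eta'$ visited by $Y$. Their branches merge at a state $z$. The parts $\alpha,\alpha'$ of these branches up to $z$ are the **arms**. The branches form a fork unless $z\in\{x,x'\}$.

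**Lemma 1.2.** *The law of $(\beta(x),\beta(x'))$, restricted to forks, is a sum of two measures $\mathsf m+\mathsf m'$ with the following property. If all forks in a set $S$ give $\gamma=g$, then*
$$\mathsf m(S)\le\mathbb P(\gamma=g)\,\mu(\mathcal A_S).$$
*Here $\mathcal A_S$ consists of the loops which, for some fork in $S$, avoid $\eta[0,x)$ and contain a path that starts at $x'$, visits all of $\alpha'$, and meets $g$ exactly at its end. The symmetric statement holds for $\mathsf m'$ and $\gamma'$.*

*Proof.* By (L2), a fork $F$ has probability $\Phi_\Omega(y,F)$, where $\Omega$ is the complement of $\eta[0,x)\cup\eta'[0,x')$. Let $\mathsf m,\mathsf m'$ be the two terms of (4). With $\zeta=\beta(x)$, (2) and (3) give
$$\mathsf m(F)=\Phi_\Omega(y,\zeta)\cdot\nu_{\Omega\setminus\zeta}(F\setminus\zeta)\,h_{\Omega\setminus x}(z,x').$$
The first factor is at most the probability that $\gamma=g$ with the given $x$.

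The remaining product is the weight of the following loops in $\Omega$, rooted at $x'$: run until $\zeta$ is hit, with loop-erasure $\alpha'$, and then run to the next visit to $x'$, avoiding $x$. These loops belong to $\mathcal A_S$.

The root can be read off the unrooted loop. Indeed, $x'$ is the first state of $\eta'$ on the loop, and exactly one visit to $x'$ is separated from the previous one by a visit to $\zeta$. Hence, for fixed $x$, the sum over $x'$ and $\alpha'$ is at most $\mu(\mathcal A_S)$. Now sum over $x$. ∎

## 2. Admissible chains

### 2.1. A clock

**Lemma 2.1.** *Assume (A). There are functions $m_n$ on $V_n$, each bounded below by a positive number, with the following property. Let $X_n$ wait an exponential time of mean $m_n(v)$ at each visit to $v$. If $X_n\to W$, then the continuous-time chains converge to $W$ in probability, locally uniformly in time.*

*Proof.* Call a time $y$-final if the path is then in $\overline B(y,1)$ and leaves $B(y,2)$ before returning there. For Brownian motion, integrate the counting measure of $y$-final times over $y\in\mathbb R^d$. The restriction of the resulting random measure to $(t,\infty)$ is a fixed function of the increments after $t$. It therefore has a constant intensity $b\in(0,\infty)$, and its mean mass before the exit time $T_D$ of a ball is $b\,\mathbb ET_D$.

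Put $m_n(v)=b^{-1}\int\mathbb P^v(0\text{ is }y\text{-final})\,dy$. The mean clock time spent before leaving $D$ is $b^{-1}$ times the integral over $y$ of the mean number of $y$-final times before leaving $D$. By (A), these numbers converge in law and have uniformly geometric tails. So mean exit times from balls converge to the Brownian ones, locally uniformly in the starting state and the centre. Adding small enough positive constants to the $m_n$ preserves this.

Clock increments along the $r$-grid thus have conditional means $r^2/d+o(1)$. Their second moments are $O(r^4)$ by Kac's moment formula. By Doob's inequality, the $j$-th grid time is $jr^2/d+O(r)$ in probability, uniformly for $j\le C/r^2$. The same holds for $W$, and the grid positions of $X_n$ converge to those of $W$. Let $r\to0$. ∎

### 2.2. Mixed chains

Let $(X_n^1)$ and $(X_n^2)$ be admissible, on disjoint state spaces, with starting states $a_n^i\to0$. Fix a large $L$, and dilate space by $L$ and time by $L^2$. Choose powers of two $\rho,R$ and a ball $\mathbb B$ with
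$$\rho\asymp\log^2L,\qquad R\asymp L/\log L,\qquad\mathbb B=B(0,L\log^2L).$$

Add new states, called **ports**, at the points of $\varepsilon\mathbb Z^d$, and let $[v]$ be the port nearest to $v$. For a port $\pi$, let $v_i(\pi)$ be a nearest state of $V_n^i$. Add one more port $\pi_0$ at the origin, which is never re-entered, with $v_i(\pi_0)=a_n^i$.

A **block of type $i$** from $\pi$ jumps to $v_i(\pi)$, follows $X_n^i$ until a Poisson clock of rate one rings, and then jumps from its current state $v$ to $[v]$. Let $H^i(\pi,\cdot)$ be the law of its last port.

We adjust the blocks to make these two laws equal. Put $H=\max(H^1,H^2)/\Sigma$, where $\Sigma=\Sigma(\pi)$ normalizes. With probability $1/\Sigma$ a block of type $i$ proceeds as above. Otherwise it is a single jump, which goes to $\pi'$ with probability $H(\pi,\pi')-H^i(\pi,\pi')/\Sigma$. By Lemma 2.1, $\Sigma\to1$ as $n\to\infty$.

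Tile $\mathbb R^d$ by cubes of side $10R$, and let $p$ be a $[0,1]$-valued function which is constant on each cube. The **mixed chain** performs at each port $\pi$ a block of type 2 with probability $p(\pi)$, and of type 1 otherwise. It is a Markov chain. The **killed chain** starts at $\pi_0$ and dies with probability $L^{-2}$ at each later port. Its port sequence $\Pi=(\pi_0,\dots,\pi_N)$ has a law independent of $p$.

**Conventions.** Estimates hold for $L$ large, then $\varepsilon$ small depending on $L$, then $n$ large depending on both, uniformly in $p$. An event is **negligible** if its probability is at most $L^{-20}\log^CL$. We write $f\lessapprox g$ for $f\le L^\kappa g$, where $\kappa>0$ may be fixed arbitrarily small. Exceptional events may depend on $\kappa$.

### 2.3. Harnack's inequality and intersection probabilities

A family of chains is **regular** if the following hold in the above order of limits, for $x\in\mathbb B$ and $\rho\le r\le R$, with constants independent of $L$.

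* **(R1)** For fixed $L$, the chain converges to Brownian motion as a curve, locally uniformly in its starting state.
* **(R2)** If $0\le h\le1$ is harmonic in $B(x,2r)$, then $\max_{B(x,r)}h\le C\min_{B(x,r)}h+L^{-10}$.
* **(R3)** Two independent chains started in $B(x,r)$ meet before leaving $B(x,5r)$ with probability at least $c$.

Since $L$ is fixed first, (R1) transfers Brownian estimates with errors smaller than any prescribed power of $L$.

**Lemma 2.2.** *The mixed chains are regular. Moreover, let $Q(v,\cdot)$ be the law of the second port visited after leaving $B(x,3r/2)$. Then*
$$Q(v,\pi)\le CQ(v',\pi),\qquad v,v'\in B(x,r),\quad\pi\in B(x,2r).\tag{5}$$

*Proof.* (R1) follows from Lemma 2.1. Let $g$ be the density of Brownian motion at an exponential time of mean one. Since $d\le3$, $g$ is in $L^2$, and its averages over $\varepsilon$-cells converge to it in $L^2$. Hence, with $T$ the exit time of $B(x,3r/2)$,
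$$\varepsilon^{-d}Q(v,\pi)-\mathbb E^v[(g*g)(\pi-W(T))]\to0$$
uniformly. The expectation is positive, continuous, and harmonic in $v$. The classical Harnack inequality gives (5).

Optional stopping gives $h(v)=\sum_{\pi\in B(x,2r)}Q(v,\pi)h(\pi)+O(e^{-cr})$, which proves (R2).

For (R3), choose a ball $B'\subset B(x,r)$ of radius $cr$, inside one cube and at distance at least $cr$ from both starting states. Let $J$ count the pairs of port visits, one by each chain before it leaves $B(x,2r)$, which lie in $B'$ within distance one of each other. The Brownian Green function gives $\mathbb EJ\ge cr^{4-d}$ and $\mathbb EJ^2\le Cr^{8-2d}$.

After such a pair, the next two blocks have the same type with probability at least $1/2$. By (B) they then meet within distance $10$ with probability at least $c$. The number $J'\le J$ of pairs followed by such a meeting therefore satisfies $\mathbb EJ'\ge c\,\mathbb EJ$. Hence $\mathbb P(J'>0)\ge(\mathbb EJ')^2/\mathbb EJ^2\ge c$. ∎

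**Lemma 2.3.** *Let $(X_n)$ be admissible. For each $\delta>0$, the exit laws of $B(x,\delta)$ from two states of $B(x,\delta')$ become close in total variation as $n\to\infty$ and then $\delta'\to0$, locally uniformly in $x$. The dilates of $(X_n)$ by $L$ form a regular family.*

*Proof.* (R1) and (R3) follow from (A) and (B). Run two chains from $B(x,r)$ until they leave $B(x,5r)$. By (1), the second hits the loop-erasure of the first with probability at least $c$. On this event the two branches in Wilson's algorithm [W96] have the same endpoint. The exit laws are therefore at distance at most $1-c$. Iterating over the radii $6^jr$ proves the first claim.

Bounded harmonic functions are thus asymptotically equicontinuous, and by (A) their limits are harmonic. This gives (R2). ∎

**Lemma 2.4.** *Outside a negligible event, a regular chain stopped on leaving $\mathbb B$ has all steps shorter than one, and satisfies the following.*

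1. *For every ball of radius $s\ge1$, there are at most $\log^5L$ disjoint time intervals in which the chain starts in the ball and moves by $s$.*
2. *For a mixed chain, each unit ball receives at most $\log^5L$ port visits.*

*Except with probability $L^{-40}$, the killed chain has $N\le L^3$, stays in $\frac14\mathbb B$, and has all blocks of diameter less than $\rho/100$.*

*Proof.* It suffices to consider Brownian motion. Each count has mean $O(\log L)$ from every starting point, so the Markov property gives an exponential tail on that scale. Take a union over polynomially many balls. The last statement holds because the displacement of Brownian motion up to an exponential time has an exponential tail. ∎

## 3. Quasi-loops

We need to know that a loop-erased path is easy to hit. For $\mathbb Z^3$ this is proved in [K07] and [SS18]. Kozma's argument uses cut points. We use erased loops instead, which requires no reversibility. In §§3.1–3.2, $X$ is a regular chain, considered until it leaves $\mathbb B$, and we assume that its steps are shorter than one.

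### 3.1. Erased loops

An **$s$-erasure** is a pair of times $t_1<t_2$ with
$$X(t_2)\in\operatorname{LE}(X[0,t_1]),\qquad|X(t_2)-X(t_1)|\ge10s.$$
For $t\ge t_2$, the loop $X[a_i,b_i]$ attached to $\operatorname{LE}(X[0,t])$ with $t_1\in[a_i,b_i]$ then has diameter at least $10s$. This is clear if $t_2\le b_i$. Otherwise (L3) forces $X(t_2)\in X[a_i,t_1]$.

**Lemma 3.1.** *There is a constant $K$ such that, for $\rho\le s\le R/K$, each interval of the $Ks$-grid contains an $s$-erasure with probability at least $c$, given the past.*

*Proof.* Let the interval start at $v$, and let $t_1$ be the exit time of $D=B(v,Ks/2)$. Given $X[0,t_1]$, let $h(y)$ be the probability that a chain started at $y$ visits
$$\operatorname{LE}(X[0,t_1])\setminus B(X(t_1),10s)$$
between its exits from $B(v,Ks/20)$ and from $D$.

A chain started at $v$ comes within $10s$ of a given point of $\partial D$, before leaving $D$, with probability at most $C/K$. By (1) and (R3), $\mathbb Eh(v)\ge c-C/K$. Fix $K$ so that this is positive. By (R2), $\mathbb E\min_{B(v,Ks/40)}h\ge c$. Finally, after $t_1$ the chain reaches $B(v,Ks/40)$ before leaving $B(v,Ks)$ with probability at least $c$. ∎

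Let $A=A(x,r)=\{y:r\le|y-x|\le2r\}$ and $A^+=\{y:r/2<|y-x|<4r\}$. A **passage** runs from an entrance to $A$ to the next exit from $A^+$. A set is **$\lambda$-hittable in $A$** if, from every state of $A$, the chain hits it before leaving $A^+$ with probability at least $\lambda$.

**Lemma 3.2.** *Let $M$ be large, $\theta\ge L^{-1}$ and $M\rho\le r\le R$. Passages can be declared unlucky, according to the path up to their end, so that:*

1. *Given the past, a passage is unlucky with probability at most $CM^2(\theta+e^{-cM})$.*
2. *If no passage is unlucky, every $\operatorname{LE}(X[0,t])$ which crosses $A$ is $c\theta/M$-hittable in $A$.*

*Proof.* Put $s=r/M$. At an $s$-grid time $\sigma$, say that a set $E$ is *struck* if the chain then visits $E\setminus B(X(\sigma),2s)$ before leaving $B(X(\sigma),10s)$. Let $E_\sigma$ be the longest initial segment of $\operatorname{LE}(X[0,\sigma])$ whose conditional probability of being struck is at most $\theta$.

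A passage is unlucky if it contains either

* (a) a $Ks$-grid time in $A$ followed by $\lfloor M/10K\rfloor$ grid intervals without an $s$-erasure, or
* (b) an $s$-grid time $\sigma$ in $A$ at which $E_\sigma$ is struck.

Both events are decided before leaving $A^+$. A passage contains $O(M^2)$ grid times on average, so Lemma 3.1 gives (1).

For (2), let $\omega=\operatorname{LE}(X[0,t])$ cross $A$. Choose an arc of $\omega$ whose ends are at least $r/4$ apart and which stays at distance at least $r/4$ from $A^c$. Suppose that all loops attached to this arc have diameter less than $10s$. The corresponding part of $X$ then stays in $A$ and contains no $s$-erasure, so (a) occurs. Hence some attached loop $X[a_i,b_i]$ on the arc reaches distance $5s$ from $\omega_i$.

Let $\sigma$ be the last $s$-grid time before $b_i$ at distance at least $2s$ from $\omega_i$. Then $\sigma>a_i$ and $|X(\sigma)-\omega_i|\le4s$, and $X[\sigma,b_i]$ stays within $5s$ of $\omega_i$. By (L3), $\omega[0,i]$ is an initial segment of $\operatorname{LE}(X[0,\sigma])$, and it is struck. Since (b) does not occur, it is longer than $E_\sigma$. Its probability of being struck therefore exceeds $\theta$.

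By (R2), $\omega$ is hit within $A^+$ with probability at least $c\theta$ from every state of $B(X(\sigma),s)$. From any state of $A$, this ball is reached within $A^+$ with probability at least $c/M$. ∎

### 3.2. Hittable sets

**Theorem 4.** *For every $\kappa>0$ there is $c>0$ such that, outside a negligible event, every $\omega=\operatorname{LE}(X[0,t])$ has the following property. Let $x\in\frac12\mathbb B$, $r\ge\rho$ and $L^\kappa r\le s\le R$. If $\omega$ meets both $B(x,r)$ and $B(x,L^\kappa r)^c$, then an independent chain satisfies*
$$\mathbb P^v\big(\text{leave }B(x,L^\kappa r)\text{ before hitting }\omega\big)\le L^{-c},\qquad v\in B(x,r),\tag{6}$$
$$\mathbb P^v\big(\text{hit }B(x,r)\text{ before }\omega\cup\mathbb B^c\big)\le L^{-c}(r/s)^{d-2},\qquad v\notin B(x,s).\tag{7}$$

*Proof.* We may take $x\in\mathbb Z^d$ and $r$ dyadic. Consider the annuli $A_j=A(x,8^j)$ with $L^{\kappa/2}r\le8^j\le L^\kappa r/16$. There are $J\asymp\log L$ of them, and the $A_j^+$ are disjoint. Constants in this proof may depend on $\kappa$.

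It suffices to show that $\omega$ is $c$-hittable in half of these annuli. Then (6) follows from the strong Markov property. For (7), the chain goes from radius $2\cdot8^j$ to radius $2\cdot8^{j-1}$ with probability at most $8^{2-d}+o(1)$. If $\omega$ is $c$-hittable in $A_j$, then with probability at least $c'$ it does so within $\mathbb B$ after hitting $\omega$. Multiply these bounds over $j$.

*Dimension three.* Observed on successive dyadic spheres, $\log_2|W-x|$ is a nearest-neighbour walk with upward probability $2/3$, and every passage contains one of its steps. For a large constant $C_1$, the total number of passages is therefore at most $C_1J$, except with probability $L^{-30}$.

By Lemma 3.2, the probability that $J/2$ of the first $C_1J$ passages are unlucky is at most
$$2^{C_1J}\big(CM^2(\theta+e^{-cM})\big)^{J/2}.$$
This is at most $L^{-30}$ for a large constant $M$ and a small constant $\theta$. Take a union over $x$ and $r$.

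*Dimension two.* Apply Lemma 3.2 with $M=\log^2L$ and $\theta=L^{-\kappa/100}$ to the annuli $A(y,8^jM\rho)$, $0\le j<J_0$. Each has $O(\log^5L)$ passages. If $J_0$ is a large constant, then outside a negligible event, for every lattice point $y\in\frac34\mathbb B$ one of these annuli has no unlucky passage. Consequently, a chain started within distance $10$ of $\omega\cap B(x,R)$ hits $\omega$ before moving $L^{\kappa/20}$ with probability at least $L^{-\kappa/50}$.

After a failed attempt, Beurling's estimate for planar Brownian motion shows that the chain returns within distance $10$ of $\omega$ before moving $L^{\kappa/4}$, except with probability $CL^{-\kappa/10}$. So with probability $1-o(1)$, one of the first $L^{\kappa/20}$ attempts succeeds, after a total displacement $o(L^{\kappa/2})$.

Finally, from any state of $A_j$, with probability at least $c$ the chain surrounds $x$ inside $A_j$ before leaving $A_j^+$. In doing so it comes near $\omega$. Thus $\omega$ is $c$-hittable in every $A_j$. ∎

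Taking $\kappa=1/2$ and undoing the dilation, Lemma 2.3 gives the following.

**Corollary 3.3.** *Let $(X_n)$ be admissible, started at $a_n\to a$. For each $\delta>0$ there is $\delta'\in(0,\delta)$ such that, for large $n$, the following holds with probability at least $1-\delta$. If $t$ precedes the exit from $B(a,1/\delta)$ and $\omega=\operatorname{LE}(X_n[0,t])$ has diameter at least $\delta$, then a chain started within $\delta'$ of $\omega$ hits it before moving $\delta$ with probability at least $1-\delta$.*

### 3.3. Critical times

Now let $X$ be the killed mixed chain and $\gamma=\operatorname{LE}(X)$. For $\rho\le s\le r\le R$, call a time $t$ **$(s,r)$-critical** if $\operatorname{LE}(X[0,t])$ visits $B(X(t),s)$ and afterwards leaves $B(X(t),r)$. Let $\omega^t$ be its part before the first such departure.

**Lemma 3.4.** *Outside a negligible event, in every ball of radius $r$ the positions of $X$ at $(s,r)$-critical times can be covered by $\lessapprox1$ balls of radius $s$.*

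*Proof.* Fix $\kappa>0$. We find a cover of size $L^{d\kappa}\log^CL$, so we may assume $r\ge100L^\kappa s$. It suffices to treat polynomially many balls $B(x,r/10)$.

Start a trial at a critical time $t$ with $X(t)\in B(x,r/10)$, end it when the chain has moved $L^\kappa s$, and wait for the next such time. The trial succeeds if it hits $\omega^t$. As long as (6) holds, this has conditional probability at least $1/2$.

Count the crossings of the current loop-erasure from $B(x,r/5)$ to $B(x,r/2)^c$. By (L2), a success lowers this count, and the count cannot rise while $X$ stays in $B(x,r/2)$. By Lemma 2.4, both this count and the number of such crossings by $X$ are $O(\log^5L)$. So there are $O(\log^{10}L)$ successes. Outside a negligible event there are therefore at most $\log^{11}L$ trials, and each is covered by $CL^{d\kappa}$ balls of radius $s$. ∎

Following [S00], say that $\gamma$ has an **$s$-quasi-loop** at $w$ if it visits $B(w,20s)$, leaves $B(w,R/2)$, and returns to $B(w,20s)$.

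**Lemma 3.5.** *If $\rho\le s\le L^{1-\kappa}$, the expected number of $w\in s\mathbb Z^d$ with an $s$-quasi-loop is at most $L^{-c(\kappa)}$.*

*Proof.* Let $\gamma_i$ be the state of return, and let $t$ be the last $s$-grid time not exceeding $a_i$. By (L3), $t$ is $(64s,R/4)$-critical, and $X$ never visits $\omega^t$ after $t$. Each $t$ arises from $O(1)$ points $w$.

By Lemmas 2.4 and 3.4 there are $\lessapprox1$ such critical grid times. At each of them, (6) with exponent $\kappa/2$ shows that $\omega^t$ is avoided with conditional probability at most $L^{-c}$. The chance of being killed before moving $64L^{\kappa/2}s$ is also at most $L^{-c}$. ∎

## 4. Interpolation

### 4.1. Loops that escape

Let $\mathcal N$ be the set of loops that meet $\gamma$ and either leave $\frac14\mathbb B$ or contain a stretch of diameter at least $\rho/50$ with no port in its interior.

**Lemma 4.1.** *Outside a negligible event, $\mu(\mathcal N)\le L^{-10}$.*

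*Proof.* Given $\gamma$, the attached loops are independent. The loop at $\gamma_i$ consists of a geometric number of independent excursions from $\gamma_i$ avoiding $\gamma[0,i)$ [LL10, Chapter 9]. Call an excursion bad if it leaves $\frac14\mathbb B$ or has a port-free stretch of diameter at least $\rho/100$. Let $f_i$ be the weight of all these excursions, and $g_i$ the weight of those that are not bad.

A loop in $\mathcal N$, cut at its visits to the first state of $\gamma$ that it contains, has a bad excursion. Hence
$$\mu(\mathcal N)\le\sum_i\sum_{j\ge1}\frac{f_i^j-g_i^j}j=-\log\prod_i\frac{1-f_i}{1-g_i}.$$
The product is the conditional probability that $X$ has no bad excursion. By Lemma 2.4, $\mathbb E[1-e^{-\mu(\mathcal N)}]\le L^{-40}$. ∎

Let $r,s$ be dyadic with $\rho\le r$ and $8r\le s\le R$. Suppose that $w\in r\mathbb Z^d$ and $\gamma$ meets $B(w,2r)$, and let $\gamma^w$ be its part up to the first entrance there. Let $\mathcal A(w,r,s)$ be the set of loops that meet $\gamma$, avoid $\gamma^w$, and contain a path which starts in $B(w,2r)$ and avoids $\gamma$ until it leaves $B(w,s)$. For other $w$, the set is empty.

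**Lemma 4.2.** *Outside a negligible event determined by $\gamma$, if $\operatorname{diam}\gamma\ge R$, then for all such $r,s$ and every ball $B$ of radius $s$,*
$$\sum_{w\in B}\mu(\mathcal A(w,r,s))\lessapprox1.\tag{8}$$
*For fixed $\kappa>0$, if $s\ge L^\kappa r$, the sum is at most $L^{-c(\kappa)}$.*

*Proof.* Assume that Lemma 4.1 holds, and that the initial segments of $\gamma$ satisfy (6) and (7) for the finitely many exponents used below. Take $Q$ from Lemma 2.2 for the ball $B(w,2r)$. Put
$$I(w)=\max_{v\notin B(w,s)}\mathbb P^v\big(\text{hit }B(w,2r)\text{ before }\gamma^w\cup\mathbb B^c\big),$$
$$O(w)=\min_{v\in B(w,2r)}\sum_{\pi\in B(w,4r)}Q(v,\pi)\,\mathbb P^\pi\big(\text{avoid }\gamma\text{ until leaving }B(w,s)\big).$$

Take a loop in $\mathcal A(w,r,s)\setminus\mathcal N$. Root it at the second port $\pi$ which its escaping path visits after first leaving $B(w,3r)$. This port lies in $B(w,4r)$. From $\pi$ the loop does four things in turn:

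1. It leaves $B(w,s)$, avoiding $\gamma$.
2. It reaches $B(w,2r)$, avoiding $\gamma^w$.
3. It makes some number of round trips out of $B(w,3r)$ and back to $B(w,2r)$. Each has probability at most $1-c/\log L$ within $\mathbb B$.
4. It leaves $B(w,3r)$ and ends at the second subsequent port, which is $\pi$.

Summing the weights and applying (5) to the last part gives
$$\mu(\mathcal A(w,r,s))\le C(\log L)\,I(w)O(w)+L^{-10}.\tag{9}$$

Next we show that
$$\sum_{w\in B}(r/s)^{d-2}O(w)\lessapprox1,\tag{10}$$
where the sum is over those $w$ for which $\gamma$ meets $B(w,2r)$. Run an independent chain $Z$ from the centre of $B$ until it leaves $\mathbb B$. Mark $w$ if $Z$ travels from $B(w,4r)$ out of $B(w,s)$ avoiding $\gamma$. Up to a negligible error, this has probability at least $c(r/s)^{d-2}O(w)/\log L$. It remains to bound the number of marked points.

Fix $\kappa'>0$. If $L^{\kappa'}r>s/100$, there are only $CL^{d\kappa'}$ points in all. Otherwise, by (6), whenever $Z$ is in one of the balls $B(w,4r)$, it hits $\gamma$ before moving $CL^{\kappa'}r$ with probability at least $1/2$. Outside a negligible event, it never fails $\log^2L$ times in succession. So each maximal stretch of $Z$ avoiding $\gamma$ marks at most $CL^{d\kappa'}\log^2L$ points. A stretch that marks a point moves by $s/2$ near $B$, and by Lemma 2.4 there are $O(\log^5L)$ such stretches. This proves (10).

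Since $I(w)\le C(r/s)^{d-2}$, (8) follows from (9) and (10).

Now let $s\ge L^\kappa r$. By (6), $O(w)\le L^{-c_1}$ with $c_1=c_1(\kappa)$. Choose $\kappa'<\min(\kappa,c_1/2d)$. The points with $|w|\le3L^{\kappa'}r$ contribute $\lessapprox L^{-c_1/2}$. For the other points, $\gamma^w$ starts outside $B(w,2L^{\kappa'}r)$, so (7) gives $I(w)\le L^{-c}(r/s)^{d-2}$. Apply (9) and (10) again. ∎

### 4.2. Changing one block

Sample $\Pi$. Given $\Pi$, sample independently, for each $k<N$, one block of each type from $\pi_k$ to $\pi_{k+1}$. Every killed mixed chain can be assembled from these blocks.

Suppose that $p$ equals $q\in(0,1)$ on a union of cubes $U$. Choose the types of all blocks except block $k$ according to $p$. Let $X$ and $X'$ use types 1 and 2 respectively for block $k$, and let $\gamma,\gamma'$ be their loop-erasures. The change is **local** if $\gamma=\gamma'$, or if they differ by exchanging two subpaths with the same ends, both inside $B(\pi_k,R)$. Call $k<N$ **pivotal** if $\pi_k\in U$, $|\pi_N|\ge R$, and the change is not local.

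**Theorem 5.** *There is $c>0$ such that*
$$\sum_k\mathbb P(k\text{ is pivotal})\le\frac{L^{-c}}{q(1-q)}.$$

*Proof.* Put $\Lambda=1/(q(1-q))$. On $\{\pi_k\in U\}$, the laws of $X$ and $X'$ are each at most $\Lambda$ times the law of the killed mixed chain. The latter does not depend on $k$. We may thus discard negligible events. In particular, we assume that $k\le L^3$, that both versions of block $k$ lie in $B(\pi_k,\rho)$, and that $\gamma,\gamma'$ satisfy Lemma 4.2.

Write $\pi=\pi_k$, and let $t_k$ be the time at which block $k$ starts. Let $\eta,\eta'$ be the two loop-erasures at the end of that block, and let $Y$ be the common future. Given the past, $Y$ is a killed mixed chain started at $\pi_{k+1}$. We use the notation $x,x',z,\alpha,\alpha'$ of Lemma 1.2.

By (L1), $\eta$, $\eta'$ and $\operatorname{LE}(X[0,t_k])$ agree up to their first state $u$ in $B(\pi,\rho)$. If $Y$ visits $\eta[0,u]$, then $\gamma=\gamma'$. So assume that $x$ and $x'$ come after $u$. Let $r\ge2\rho$ be the least dyadic number with
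$$\eta[u,x]\cup\eta'[u,x']\subset B(\pi,r).$$
If $r>2\rho$, then by (L2) the time $t_k$ is $(\rho,r/2)$-critical, and $Y$ avoids $\omega^{t_k}$.

Let $\mathcal C_{2\rho}$ be the set of all indices. For $r>2\rho$, let $\mathcal C_r$ be the set of $k$ for which $t_k$ is $(\rho,r/2)$-critical. For $r\le R$, Lemmas 2.4 and 3.4 give
$$\#\{k\in\mathcal C_r:\pi_k\in B(w,r)\}\lessapprox1\quad\text{for every }w.\tag{11}$$

Let $r_1\asymp L^{1-\kappa_1}$ be dyadic, where $\kappa_1<1/4$ is fixed in the first case below.

*Case 1: $r\ge r_1$.* Then $k\in\mathcal C_{r_1}$, and $Y$ avoids the corresponding segment $\omega^{t_k}$. By (6) with exponent $1/2$, and allowing for early killing, this has conditional probability at most $L^{-c_1}$, where $c_1$ does not depend on $\kappa_1$. By (11), $\#\mathcal C_{r_1}\lessapprox L^{d\kappa_1}$. Fix $\kappa_1<c_1/2d$. The contribution is $\lessapprox\Lambda L^{-c_1/2}$.

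In the remaining cases $r<r_1$, so a pivotal $k$ has an arm leaving $B(\pi,R)$. Let $w_k$ be the point of $r\mathbb Z^d$ nearest to $\pi$.

*Case 2: $r<r_1$ and $z\in B(\pi,16r)$.* Then $\gamma$ or $\gamma'$ has an $r$-quasi-loop at $w_k$. By (11) and Lemma 3.5, each $r$ contributes $\lessapprox\Lambda L^{-c}$.

*Case 3: $r<r_1$ and $z\notin B(\pi,16r)$.* The branches form a fork. Apply Lemma 1.2 given the past. By symmetry it suffices to bound the part $\mathsf m$.

Let $s\le R/2$ be the largest dyadic number such that $\alpha'$ leaves $B(\pi,2s)$. Then $s\ge8r$. The loops of Lemma 1.2 avoid $\gamma[0,u]$, which contains $\gamma^{w_k}$. They therefore belong to $\mathcal A(w_k,r,s)$.

Let $L^{-c_2}$ be the bound of Lemma 4.2 for $\kappa=\kappa_1/2$, and put $\kappa_2=\min(\kappa_1/3,c_2/2d)$. If $s>L^{1-\kappa_2}$, then $s\ge L^{\kappa_1/2}r$. By Lemma 1.2 and (11), the pair $(r,s)$ contributes
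$$\lessapprox\Lambda\,\mathbb E\sum_w\mu(\mathcal A(w,r,s))\lessapprox\Lambda(L/s)^dL^{-c_2}\le\Lambda L^{-c_2/2}.$$
The expectation here is restricted to paths $\gamma$ of diameter at least $R$ that satisfy Lemma 4.2.

If $s\le L^{1-\kappa_2}$, then $\alpha'\subset B(\pi,4s)$, so it is $\alpha$ that leaves $B(\pi,R)$. Hence $\gamma$ has an $s$-quasi-loop at the point of $s\mathbb Z^d$ nearest to $w_k$. The sum over $w$ may be restricted accordingly. By (8) and Lemma 3.5, the contribution is again $\lessapprox\Lambda L^{-c}$.

There are $O(\log^2L)$ pairs $(r,s)$, and the theorem follows. ∎

### 4.3. Changing all blocks

Let $\gamma^i$ be the loop-erasure of the chain assembled from blocks of type $i$ only. The paths $\gamma^1,\gamma^2$ are independent given $\Pi$.

**Lemma 4.3.** *As $L\to\infty$, $\mathbb P(\operatorname{dist}(\gamma^1,\gamma^2)>CR)\to0$.*

*Proof.* With probability tending to one, $|\pi_N|\ge R$. Divide the cubes into $2^d$ classes by the parities of their coordinates, and convert one class $U$ at a time.

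Give the blocks independent uniform labels $\xi_k\in[0,1]$. Raise $q$ from $0$ to $1$, switching a block that starts in $U$ to type 2 when $q=\xi_k$. Since $\mathbb EN=L^2$, with probability $1-O(1/L)$ all labels lie in $[L^{-3},1-L^{-3}]$. By Theorem 5, the expected number of pivotal switches in this range is at most
$$\int_{L^{-3}}^{1-L^{-3}}\frac{L^{-c}}{q(1-q)}\,dq\le CL^{-c}\log L.$$
So with probability tending to one, all switches are local.

The $R$-neighbourhoods of the cubes of $U$ are disjoint. In the loop-erasure, replace each maximal run of states in one of these neighbourhoods by the name of its cube. Local switches do not change the resulting sequence. The whole round therefore moves the loop-erasure by at most $CR$, and there are $2^d$ rounds. ∎

We next remove the ports. Let $X=X_n^i$ be the original chain, dilated, with an independent Poisson clock $\tau_1<\tau_2<\cdots$. Let $N$ be an independent geometric variable of mean $L^2$. Put $\Pi(X)=(\pi_0,[X(\tau_1)],\dots,[X(\tau_N)])$.

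**Lemma 4.4.** *Fix $L$. The chain $X$ can be coupled with the killed chain of type $i$ so that, with probability tending to one as $n\to\infty$ and then $\varepsilon\to0$, we have $\Pi=\Pi(X)$ and $\gamma^i$ is $\operatorname{LE}(X[0,\tau_N])$ with a port added at each end.*

*Proof.* We first show that for each $k\ge1$,
$$\lim_{r\to0}\limsup_n\mathbb P\big(k<N,\ \operatorname{LE}(X[0,\tau_N])\cap B(X(\tau_k),r)\ne\emptyset\big)=0.\tag{12}$$
Take $\delta$ small, $\delta'$ from Corollary 3.3, and $r\ll\delta'$. Let $\sigma$ be the first time after $\tau_k$ at which $X$ has moved $\delta'/2$. Up to an event of small probability, $|X(\tau_k)|>2\delta$, the chain moves $3\delta$ before the next ring, and it avoids $B(X(\tau_k),r)$ between $\sigma$ and $\tau_N$.

If the loop-erasure nevertheless meets this ball, then the part of $\operatorname{LE}(X[0,\sigma])$ up to its first entrance to the ball is avoided between $\sigma$ and $\tau_N$. This has small probability by the corollary, which proves (12).

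Let the two chains move together until a ring, say at $v$. The chain with ports passes through $[v]$ to a state near $v$. By Lemma 2.3, couple them to leave $B(v,r)$ at the same state, and let them move together from there. A ring during this repair has probability $O(r^2)$.

If all repairs succeed, then $\Pi=\Pi(X)$, and the last exits outside the balls $B(X(\tau_k),r)$, $1\le k<N$, agree except for the steps from $\pi_0$ and to $\pi_N$. Conclude by (L1) and (12), letting $r\to0$ last. ∎

### 4.4. The limit process

*Proof of Theorems 1 and 2.* By translation, assume that the chains start near $0$. Undo the dilation and use the clock of Lemma 2.1. Then $S=\tau_N/L^2$ is an independent exponential variable of mean one.

Suppose that $X_n^1\to W$ and $X_n^2\to W$ on one probability space, and let $\delta>0$. Two conditionally independent variables that are close to each other are both close to a function of the conditioning variable. Since $R/L\to0$, Lemmas 4.3 and 4.4 give $L$, $\varepsilon$ and curve-valued functions $\Gamma_n$ such that, for large $n$,
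$$\mathbb P\big(\operatorname{dist}(\operatorname{LE}(X_n^i[0,S]),\Gamma_n(\Pi(X_n^i)))>\delta\big)<\delta,\qquad i=1,2.$$
Use the same rings for both chains. Since $L$ and $\varepsilon$ are now fixed, $\Pi(X_n^1)=\Pi(W)=\Pi(X_n^2)$ with probability tending to one. The distance between the two loop-erasures therefore tends to zero in probability.

Applied to two subsequences of one sequence, this shows that $\operatorname{LE}(X_n[0,S])$ is Cauchy in probability. Its limit is approximated by functions of $W[0,S]$ and the rings. Given $S$, the rings are independent of $W$ and of the limit, so the limit is a Borel function of $W[0,S]$. Any two admissible sequences can be realized with the same $W$, so this function does not depend on the sequence or on the coupling.

Now let $T_n,T$ be as in Theorem 2. Counting grid steps as in Lemma 2.1 shows that $T_n\to T$ in clock time. We claim that for every $\delta>0$,
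$$\lim_{\theta\to0}\limsup_n\mathbb P\Big(\sup_{|t-T|\le\theta}\operatorname{dist}\big(\operatorname{LE}(X_n[0,t]),\operatorname{LE}(X_n[0,T_n])\big)>\delta\Big)=0.\tag{13}$$
This is clear on $\{T=0\}$. Otherwise choose $t'<T$ with $\operatorname{diam}W[t',T]<\delta/4$. Since $W(T)\notin W[0,t']$, a small ball about $W(T)$ lies at positive distance from $W[0,t']$. For small $\theta$ and large $n$, with high probability $X_n$ avoids this ball up to $t'$ and stays inside it during $[T-\theta,T+\theta]$. By (L1), the loop-erasures in (13) agree until they enter the ball. After that they use only states visited after $t'$. This proves (13).

A deterministic time $t>0$ satisfies $W(t)\notin W[0,t)$ almost surely. Combine (13) with the convergence at $S$, conditioned on $t-\theta<S<t$. It follows that $\operatorname{LE}(X_n[0,t])$ converges in probability to a function $\mathcal L_t(W[0,t])$ which does not depend on the sequence.

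The time parametrization of a Brownian curve is a Borel function of the curve, obtained by counting grid steps. For a curve $w$ with this parametrization and duration $T$, define
$$\mathcal L(w)=\lim_{t\uparrow T,\ t\in\mathbb Q}\mathcal L_t(w[0,t]),$$
and put $\mathcal L(w)=w$ when this is undefined. By (13), the limit exists almost surely for $W[0,T]$ on $\{T>0\}$, and $\operatorname{LE}(X_n[0,T_n])\to\mathcal L(W[0,T])$. This proves Theorem 2.

In Theorem 1, Brownian motion leaves $\overline D$ immediately after hitting $\partial D$, so the stopped curves converge. Also $W(T)\in\partial D$ while $W[0,T)\subset D$. Hence Theorem 2 applies. ∎

*Proof of Theorem 3.* Assume (B), couple the $j$-th chain to $W^j$, and use induction on $j$. Let $T^j$ be the time at which $W^j$ is stopped. Since the earlier branches converge, the $j$-th chain cannot stop appreciably before $T^j$. By Corollary 3.3, once it comes near those branches it hits them soon afterwards with high probability. The stopped curves therefore converge. As $T^j$ is the first hitting time of a closed set, Theorem 2 gives convergence of the $j$-th branch.

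Conversely, take $k=2$ and $D=B(y,4r)$, with starting points in $B(y,r)$. Apply (1) and the first part to simple random walk, which is admissible (§5). This shows that $W^2$ is stopped inside $D$ with probability at least $c$. If Wilson's algorithm for $X_n$ converges, the second chain is stopped inside $D$ with probability at least $c-o(1)$. It has then met the first chain, which is (B). ∎

## 5. Examples

**Lattice walks.** An irreducible walk on $\mathbb Z^d$ with mean zero and finite scalar covariance, scaled by $1/n$, is admissible. Condition (A) is Donsker's theorem.

For (B), start two walks within distance $\sqrt m$ of each other, and let $J$ count the pairs $i,j\le m$ with $X_i=Y_j$. The local limit theorem gives $\mathbb EJ\ge cm^{2-d/2}$ and $\mathbb EJ^2\le Cm^{4-d}$, so they meet with probability at least $c$. Take $m=(\theta rn)^2$, with $\theta$ so small that moving $rn$ in $m$ steps has probability below $c/4$. By (A), the two walks can first be brought within distance $\theta rn$ with probability at least $c(\theta)$.

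**Isotropic graphs.** For the isotropic graphs of [K07], (A) follows from the coupling in §3.4 of that paper, and (B) from its §2.6. All of them therefore have the same scaling limit. No isotropic interpolation between them is needed.

**Percolation.** For supercritical bond percolation on $\mathbb Z^d$, simple random walk on the infinite cluster, scaled by $1/n$, is almost surely admissible. We use two known results:

* The invariance principle holds almost surely from each fixed vertex [BB07, MP07].
* Around each vertex, Gaussian heat kernel bounds, the Harnack inequality, and comparability of graph and Euclidean distances hold beyond a random scale with stretched-exponential tail [B04, AP96].

By Borel–Cantelli, the latter estimates hold throughout $B(0,n^2)$ beyond scale $\log^Cn$. Fix an error tolerance. For a large $n_0$, the vertices from which the invariance principle holds within this tolerance at all scales $n\ge n_0$ have positive density. By the ergodic theorem, for large $n$ every vertex of $B(0,Cn)$ lies within $\theta n$ of such a vertex. The Harnack inequality couples the walks from these two vertices before they move $\sqrt\theta\,n$, except with probability $C\theta^c$. Letting $\theta\to0$ gives (A). The heat kernel bounds and the second moment calculation above give (B).

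### 5.1. Invariance

If $\varphi$ is a similarity, moving the states by $\varphi$ preserves admissibility and commutes with loop-erasure. Hence $\mathcal L(\varphi\circ W)=\varphi\circ\mathcal L(W)$ almost surely.

For $d=3$ the same holds for $\iota(x)=x/|x|^2$, when $W$ is stopped on leaving a bounded smooth domain whose closure avoids $0$. Take simple random walk on $n^{-1}\mathbb Z^3$, conditioned to hit $0$ before leaving $B(0,n)$. Place each state $v\ne0$ at $\iota(v)$, and make $0$ an absorbing state placed at distance $2n$.

By the Kelvin transform, $\iota$ maps Brownian motion conditioned to hit $0$ to a time change of Brownian motion. This gives (A) away from the origin. For starting points tending to the origin, first wait until the chain reaches a small sphere about it. For (B), use (A) to bring both chains into a ball of radius $cr$ at distance at least $r/2$ from the origin. Near that ball, $\iota$ is close to a similarity and the conditioning changes probabilities by bounded factors. So the sequence is admissible.

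Up to the exit from the domain, the density of the conditioned walk with respect to simple random walk converges to a positive continuous function of the endpoint. Applying Theorem 1 to both sequences gives
$$\mathcal L(\iota\circ W)=\iota\circ\mathcal L(W)\quad\text{almost surely}.$$
This is a pathwise counterpart of the inversion invariance in [CLS26].
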